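# Three-party set disjointness beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study set disjointness for three players in the number-on-forehead model. On a universe of size $N$, the best randomized lower bound has been $\Omega(\sqrt N)$, even for simultaneous and one-way protocols.

- We prove a lower bound of $\Omega(N^{2/3})$ for all protocols in which two players interact freely and the third announces the answer. This covers simultaneous and one-way protocols, and it holds for information cost. Quantum protocols with the same pattern of communication need only $O(\sqrt N)$ qubits.
- We show how to remove the third player. What remains is a two-party stage of small information cost, followed by a test of small factorization norm.
- We prove that such a two-stage scheme cannot solve disjointness on $n$ elements unless the first stage reveals $\Omega(n)$ bits or the test has norm $2^{\Omega(\sqrt n)}$.

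The case in which all three players interact remains open.

## 1 Introduction

Information complexity has given a very detailed picture of two-party set disjointness. The linear lower bound of [KS92, Raz92] received an information-theoretic proof in [BJKS04]. Braverman, Garg, Pankratov and Weinstein [BGPW13] then found the leading constant for vanishing error. Dagan, Filmus, Hatami and Li [DFHL18] showed that error $\varepsilon$ lowers this constant by $\Theta(h(\varepsilon))$, where $h$ is the binary entropy.

With one more player, even the exponent is unknown. In the number-on-forehead model [CFL83] there are three sets $x,y,z\subseteq[N]$. Alice sees $(x,y)$, Bob sees $(x,z)$, and Charlie sees $(y,z)$. The problem $\mathrm{DISJ}_N$ asks whether $x\cap y\cap z$ is empty. The two-party method does not carry over, because it reduces to a single coordinate. Here the other coordinates give each pair of players shared secrets, with which they can compute on one coordinate privately.

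**The square-root barrier:** An argument of Wigderson gives $\Omega(\sqrt N)$ for one-way protocols; see [BHK01, VW09]. Protocols in which one player speaks only at the start were treated in [BPSW06, BRW08]. For general protocols, the first polynomial bounds are due to Lee and Shraibman [LS09a] and to Chattopadhyay and Ada [CA08]. This line of work culminated in Sherstov's bound of $\Omega(\sqrt N)$ [She14]. Deterministic protocols need $\Omega(N)$ bits [RY15].

Sherstov's bound also holds for quantum protocols, and for them it is tight: Alice and Bob can run the protocol of Aaronson and Ambainis [AA05] on $x\cap y$ and $z$. Recent work gives a randomized lifting theorem for one-way protocols [Wan26] and an exponential quantum advantage [WWY26], but for other functions. To the best of our knowledge, no randomized lower bound of $\omega(\sqrt N)$ was known for three-party disjointness, even for simultaneous protocols.

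### 1.1 Our contributions

**A lower bound of $N^{2/3}$:** Call a protocol a *listener protocol* if Alice and Bob talk for any number of rounds, after which Charlie announces the answer. One-way and simultaneous protocols are special cases. Theorem 2.2 shows that listener protocols need $\Omega(N^{2/3})$ bits. The quantum protocol above has this pattern, so its speedup over classical listener protocols is polynomial.

As in [BJKS04, BGPW13, DFHL18], we measure information under a distribution supported on disjoint inputs. For our distribution the bound is tight up to a constant factor.

**Removing the third player:** The set $x$ will select $n$ of the $N=nm$ elements. Theorem 2.4 replaces Charlie by a two-party test of norm $2^{O(n/m)}$. We refine the transcript so as to minimize an entropic potential. At the minimum, two channels that describe Charlie's uncertainty are hypercontractive, and this bounds the norm.

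The refinement serves the same purpose as the decompositions into spread graphs in [KLM24, AFK+24], which are used in [WWY26]. Optimizing over splittings of a distribution goes back to Ma and Ishwar [MI13]. The link between information inequalities and hypercontractivity is due to Nair [Nai14]. Hard instances built from pointers appear in most earlier work on this problem.

**Two-party disjointness with a test of small norm:** The test is applied only after a classical stage that may reveal $\Omega(n)$ bits, so Razborov's bound for matrices of small norm [Raz03] does not apply directly. In Theorem 2.5 we eliminate the classical stage exactly. The players share a sample of the input and the transcript, and each resamples part of that input while keeping the transcript fixed.

### 1.2 Preliminaries

#### 1.2.1 Notation and basic estimates

Logarithms are binary, and $D(\cdot\|\cdot)$ is relative entropy. All random variables have finite range. We identify sets with their indicator vectors, and write $s_\alpha$ for the restriction of $s$ to $\alpha$ and $\bar\alpha$ for the complement of $\alpha$. The distribution $\nu$ is uniform on $\{00,01,10\}$. Thus $\nu^n$ is uniform on pairs of disjoint subsets of $[n]$, and each of its marginals is $\mathrm{Ber}(1/3)^n$.

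Norms $\|F\|_p$ of functions are taken with respect to the probability distribution in question. We write $\|\cdot\|_{S_p}$ for Schatten norms of operators between $L_2$ spaces. We use three standard facts.

- Hölder's inequality for Schatten norms: $\|\mathsf A\mathsf B\mathsf C\|_{S_1}\le\|\mathsf A\|_{S_4}\|\mathsf B\|_{S_2}\|\mathsf C\|_{S_4}$.
- If $1\le p\le q$ and an operator has $L_p\to L_q$ norm at most $C$, then its $n$-th tensor power has norm at most $C^n$. This follows from Minkowski's integral inequality.
- The Markov brothers' inequality: a real polynomial of degree at most $k$ that is bounded in absolute value by $C$ on an interval of length 1 has derivative bounded by $2Ck^2$ there.

#### 1.2.2 Communication and information complexity

Protocols may use public and private coins. The transcript $\Pi$ of a listener protocol consists of the public coins and the messages of Alice and Bob. Its *information cost* under an input distribution is $I(\Pi;XYZ)$, which is at most the number of bits sent. Charlie *accepts* when he declares the sets disjoint. He does so with a probability $\phi_\Pi(y,z)$. Error is measured on the worst input.

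Adapting a term from [PP16], we call a random variable $\Gamma$ a *pseudo-transcript* if there are nonnegative functions $f_\gamma,g_\gamma$ such that, for all inputs,
$$\Pr[\Gamma=\gamma\mid x,y,z]=f_\gamma(x,y)\,g_\gamma(x,z).$$
The transcript of a listener protocol is a pseudo-transcript.

#### 1.2.3 Hypercontractivity and relative entropy

The following duality is known [CC09, Nai14]. We include its short proof.

**Lemma 1.1.** *Let $(A,Y)\sim P$, let $\theta_1,\theta_2\in(0,1]$, and let $C\ge0$. The following are equivalent.*

*(a) For all $F,G\ge0$, we have $\mathbb E_P[F(A)G(Y)]\le 2^C\|F\|_{1/\theta_1}\|G\|_{1/\theta_2}$.*

*(b) For every distribution $Q$ supported within the support of $P$,*
$$D(Q\|P)\ge\theta_1D(Q_A\|P_A)+\theta_2D(Q_Y\|P_Y)-C.$$

*Proof.* For $\varphi\ge0$ we have $\mathbb E_Q\log\varphi-D(Q\|P)\le\log\mathbb E_P\varphi$, with equality when $Q\propto\varphi P$.

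Assume (a), and take $\varphi=FG$ with $F=(Q_A/P_A)^{\theta_1}$ and $G=(Q_Y/P_Y)^{\theta_2}$. Both norms in (a) equal 1, and (b) follows.

Assume (b), and take $Q\propto FGP$. Then
$$\log\mathbb E_P[FG]\le C+\theta_1\big(\mathbb E_Q\log F^{1/\theta_1}-D(Q_A\|P_A)\big)+\theta_2\big(\mathbb E_Q\log G^{1/\theta_2}-D(Q_Y\|P_Y)\big).$$
The right side is at most $C+\log\|F\|_{1/\theta_1}+\log\|G\|_{1/\theta_2}$. ∎

## 2 Main results

### 2.1 Three-party set disjointness

Take the universe $[n]\times[m]$. A vector $x\in[m]^n$ represents the set $\{(i,x_i):i\in[n]\}$. For $y,z\subseteq[n]\times[m]$, put
$$s=(y_{i,x_i})_{i\in[n]},\qquad t=(z_{i,x_i})_{i\in[n]},\qquad a=(x,s),\qquad b=(x,t).$$
Then $|x\cap y\cap z|=|s\cap t|$. Capital letters denote the corresponding random variables.

Every pair $(s,t)$ defines a random input: choose $X$ uniformly, write $s$ and $t$ into the entries of $Y$ and $Z$ selected by $X$, and fill all other entries with independent $\mathrm{Ber}(1/3)$ bits. Let $\mu$ be the resulting distribution when $(S,T)\sim\nu^n$. It is supported on disjoint inputs. Throughout, $\delta=5\cdot10^{-6}$.

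**Theorem 2.1.** *There is a constant $C$ such that the following holds for $n\ge10^5$ and $m\ge C\sqrt n$. Every listener protocol that solves disjointness on $[n]\times[m]$ with error $10^{-3}$ has information cost greater than $\delta n$ under $\mu$. This remains true under the promise that $|x\cap y\cap z|\le1$.*

The proof is in Section 2.3. The bound has the right order, since on these inputs Alice can send $s$ and Bob can reply with the answer.

**Theorem 2.2.** *For every fixed $\varepsilon<1/2$, every listener protocol for $\mathrm{DISJ}_N$ with error $\varepsilon$ communicates $\Omega(N^{2/3})$ bits. In particular, this holds for one-way and simultaneous protocols.*

*Proof.* Alice and Bob repeat the protocol a constant number of times, and Charlie takes the majority. This lowers the error to $10^{-3}$. Choose $n=\lfloor(N/2C)^{2/3}\rfloor$ and $m=\lceil C\sqrt n\rceil$, so that $nm\le N$, and apply Theorem 2.1. In a simultaneous protocol, Charlie can play the referee. ∎

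### 2.2 Removing the third player

**Definition 2.3.** A *hybrid scheme* on $[n]$ has a finite set of labels. Each label $r$ comes with functions $p_r,q_r\colon\{0,1\}^n\to\mathbb R_{\ge0}$ and with Euclidean vectors $u_r(s),v_r(t)$. For all $s,t$ we require
$$\sum_rp_r(s)q_r(t)=1,\qquad M_r(s,t):=\langle u_r(s),v_r(t)\rangle\in[0,1].$$
On input $(s,t)$, the scheme draws a label $\Lambda$ with $\Pr[\Lambda=r]=p_r(s)q_r(t)$, and accepts with probability $M_\Lambda(s,t)$.

Let $(S,T)\sim\nu^n$. The *information* of the scheme is $I(\Lambda;ST)$. Its *norm* is the larger of $\mathbb E\|u_\Lambda(S)\|^2$ and $\mathbb E\|v_\Lambda(T)\|^2$. It is *correct* if it accepts $(S,T)$ with probability at least $0.995$, and accepts each pair with $|s\cap t|=1$ with probability at most $0.005$.

**Theorem 2.4.** *There is a constant $K$ such that the following holds for $m\ge2K$. Suppose that a listener protocol has error at most $10^{-3}$ on inputs with $|x\cap y\cap z|\le1$, and information cost at most $\delta n$ under $\mu$. Then there is a correct hybrid scheme on $[n]$ with information at most $10^{-4}n$ and norm at most $2^{3000Kn/m}$.*

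*Proof.* See Section 3. ∎

### 2.3 Two-party disjointness with a test of small norm

**Theorem 2.5.** *If a correct hybrid scheme on $[n]$ has information at most $10^{-4}n$ and norm at most $2^d$, where $d\ge0$, then $d\ge\sqrt n/43-2$.*

*Proof.* See Section 4. ∎

*Proof of Theorem 2.1.* Take $C=3\cdot10^5K$. If the information cost were at most $\delta n$, Theorem 2.4 would give a correct scheme with information at most $10^{-4}n$ and norm at most $2^{\sqrt n/100}$. For $n\ge10^5$ this contradicts Theorem 2.5. ∎

Theorem 2.5 also has a two-party consequence. The acceptance probabilities of a $q$-qubit protocol, even with prior entanglement, have the form $\langle u(s),v(t)\rangle$ with vectors of length $2^{O(q)}$ [LS09b]. Hence a bounded-error protocol for two-party disjointness on $[n]$ that sends $c$ classical bits and then $q$ qubits has $c+q^2=\Omega(n)$. Wu, Yang and Yao [WYY25] proved tradeoffs of this form for functions composed with an inner product gadget of logarithmic size.

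## 3 Proof of Theorem 2.4

Put $\lambda=K/m\le1/2$, where $K$ is chosen in Lemma 3.1. For a distribution $P$ on inputs, define the potential
$$\Psi(P)=I(A;Y)+I(B;Z)-\tfrac12H(AB)-\lambda H(Y)-\lambda H(Z).$$
For a random variable $U$ that is jointly distributed with the input, define
$$\Delta_A(U)=I(U;AY)-I(U;A)-(1-\lambda)I(U;Y),$$
and define $\Delta_B(U)$ in the same way from $(B,Z)$. Expanding into entropies gives
$$I(A;Y\mid U)-I(A;Y)+\lambda I(U;Y)=\Delta_A(U).\tag{1}$$
Writing $P_U$ for the distribution of the input conditioned on $U$, we obtain
$$\mathbb E_U\Psi(P_U)-\Psi(P)=\Delta_A(U)+\Delta_B(U)+\tfrac12I(U;AB).\tag{2}$$

### 3.1 The pointer distribution

The first lemma limits how far any conditioning can lower the potential of $\mu$.

**Lemma 3.1.** *There is a constant $K$ such that, if $m\ge2K$ and the input has distribution $\mu$, then every $U$ satisfies*
$$\Delta_A(U)\ge-\tfrac18I(U;A)-\delta n,\qquad\Delta_B(U)\ge-\tfrac18I(U;B)-\delta n.$$

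*Proof.* By symmetry it suffices to treat $A$. Let $q=1/\lambda\ge2$ and $\overline F(y)=\mathbb E[F(A)\mid Y=y]$. We claim that for $F\ge0$,
$$\|\overline F\|_q\le2^{\delta n}\|F\|_{8/7}.\tag{3}$$
The pair $(A,Y)$ consists of $n$ independent blocks, so by tensorization we may assume $n=1$. In that case $Y\sim\mathrm{Ber}(1/3)^m$ is independent of $X$, and
$$\overline F(y)=\frac1m\sum_{j=1}^mF(j,y_j).$$

Normalize so that $\|F\|_{8/7}=1$. For a threshold $\tau$, split $F=F_0+F_1$ with $F_0=F\cdot1_{F\le\tau}$. Each value of a bit has probability at least $1/3$, so for every $y$,
$$\overline{F_1}(y)\le3\,\mathbb E F_1\le3\tau^{-1/7}.$$

The variable $\overline{F_0}(Y)$ is an average of $m$ independent variables in $[0,\tau]$, and its mean is at most 1. By Hoeffding's inequality it deviates from its mean by more than $u$ with probability at most $2e^{-2mu^2/\tau^2}$. Integrating this tail bounds the $L_q$ norm of the deviation by $\tau\sqrt{q/m}=\tau/\sqrt K$. Therefore
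$$\|\overline F\|_q\le1+3\tau^{-1/7}+\tau/\sqrt K.$$
Choosing first $\tau$ and then $K$ large makes this at most $2^\delta$, which proves (3).

By Hölder's inequality, (3) gives Lemma 1.1(a) with $\theta_1=7/8$, $\theta_2=1-\lambda$ and $C=\delta n$. Apply (b) to the distribution of $(A,Y)$ conditioned on each value of $U$, and average. The result is
$$I(U;AY)\ge\tfrac78I(U;A)+(1-\lambda)I(U;Y)-\delta n.\qquad∎$$

### 3.2 A stable refinement of the transcript

Let $\kappa(y\mid a)$ be the distribution of $Y$ given $A=a$ under $\mu$. Then
$$\mu(x,y,z)=m^{-n}\,\nu^n(s,t)\,\kappa(y\mid a)\,\kappa(z\mid b).$$
Multiplying by $f(x,y)g(x,z)$ preserves the separation of $y$ from $z$. Consequently, after conditioning on any value of a pseudo-transcript,
$$Y-A-B-Z\quad\text{is a Markov chain.}\tag{4}$$

Fix a protocol as in Theorem 2.4, with transcript $\Pi$.

**Lemma 3.2.** *There is a pseudo-transcript $\Gamma$ that determines $\Pi$ and has the following properties under $\mu$.*

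*(i) $I(\Gamma;AB)\le20\delta n$.*

*(ii) $I(A;Y\mid\Gamma)\le2n$ and $I(B;Z\mid\Gamma)\le2n$.*

*(iii) Let $P$ be $\mu$ conditioned on a value of $\Gamma$ of positive probability. For every $G\ge0$, with all norms taken under $P$,*
$$\big\|\mathbb E_P[G(Y)\mid A]\big\|_2\le\|G\|_{1/(1-\lambda)}.$$
*The same holds for $(B,Z)$.*

*Proof.* **Choice of $\Gamma$.** Let $\mathcal C$ be the cone of functions $w=f(x,y)g(x,z)$ with $f,g\ge0$. It is closed, because membership says that each matrix $w(x,\cdot,\cdot)$ is nonnegative and has rank at most one.

For $w\in\mathcal C$ with $\mathbb E_\mu w>0$, let $\mu_w\propto w\mu$ and $\psi(w)=(\mathbb E_\mu w)\,\Psi(\mu_w)$. Put $\psi(w)=0$ otherwise. Since $\Psi$ is bounded and continuous, $\psi$ is continuous and positively homogeneous.

The set of pairs $(w,\psi(w))$ with $w\in\mathcal C$ and $\|w\|_{\ell_1}=1$ is compact, and so is its convex hull. Hence every $w\in\mathcal C$ has a finite decomposition $w=\sum_jw_j$, with $w_j\in\mathcal C$, that minimizes $\sum_j\psi(w_j)$.

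Take such a decomposition of $w_\pi=\Pr[\Pi=\pi\mid x,y,z]$ for every transcript $\pi$. Define $\Gamma$ by
$$\Pr[\Gamma=(\pi,j)\mid x,y,z]=w_{\pi,j}(x,y,z).$$
This defines $\Gamma$ on all inputs, including those outside the support of $\mu$.

**Proof of (i) and (ii).** By minimality, $\mathbb E\Psi(\mu_\Gamma)\le\mathbb E\Psi(\mu_\Pi)$. Each of $\Delta_A(\Pi)$, $\Delta_B(\Pi)$ and $I(\Pi;AB)$ is at most the information cost $\delta n$. So (2) gives
$$\Delta_A(\Gamma)+\Delta_B(\Gamma)+\tfrac12I(\Gamma;AB)\le\tfrac52\delta n.\tag{5}$$
By Lemma 3.1 the left side is at least $\frac14I(\Gamma;AB)-2\delta n$. This proves (i).

Applying Lemma 3.1 only to $\Delta_B$ in (5) gives $\Delta_A(\Gamma)\le4\delta n$. Since $I(A;Y)=n\,h(1/3)\le n$, identity (1) yields $I(A;Y\mid\Gamma)\le2n$. The bound for $(B,Z)$ is symmetric.

**Proof of (iii).** Let $w$ be the weight of the given value of $\Gamma$, so that $P=\mu_w$. For a function $\varphi(x,y)\in[0,1]$, both $\varphi w$ and $(1-\varphi)w$ lie in $\mathcal C$. Let $U$ be a bit that equals 1 with probability $\varphi(X,Y)$. Minimality and (2) show that, under $P$,
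$$\Delta_A(U)+\Delta_B(U)+\tfrac12I(U;AB)\ge0.$$
By (4) we have $I(U;AB)=I(U;A)$ and $I(U;BZ)=I(U;B)$. The second equality gives $\Delta_B(U)\le0$. Hence
$$I(U;AY)\ge\tfrac12I(U;A)+(1-\lambda)I(U;Y).\tag{6}$$

Now let $Q$ be a distribution of $(A,Y)$ supported within the support of $P_{AY}$. The pairs $(A,Y)$ and $(X,Y)$ determine each other. So for small $\eta>0$ we may take $\varphi=\eta Q/P_{AY}$ on that support, and $\varphi=0$ elsewhere.

Let $V$ be any of $AY$, $A$ and $Y$. Given $U=1$, the distribution of $V$ is $Q_V$. Given $U=0$, it is $(P_V-\eta Q_V)/(1-\eta)$. Thus
$$I(U;V)=\eta D(Q_V\|P_V)+O(\eta^2).$$
Divide (6) by $\eta$ and let $\eta\to0$. We obtain Lemma 1.1(b) with $\theta_1=1/2$, $\theta_2=1-\lambda$ and $C=0$. Part (a) of that lemma, with $F=\mathbb E_P[G(Y)\mid A]$, gives (iii). The argument for $(B,Z)$ is symmetric. ∎

### 3.3 From hypercontractivity to a test of small norm

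Let $L=3000n$. Fix a value $\gamma=(\pi,j)$ of positive probability under $\mu$, and let $P$ be $\mu$ conditioned on it. On the supports of the marginals, define
$$k_\gamma(a,y)=\frac{P(a,y)}{P(a)P(y)},\qquad\ell_\gamma(b,z)=\frac{P(b,z)}{P(b)P(z)}.$$
Obtain $k,\ell$ from $k_\gamma,\ell_\gamma$ by replacing every value larger than $2^L$ with 0. Set
$$M_\gamma(a,b)=\sum_{y,z}P(y)P(z)\,k(a,y)\,\phi_\pi(y,z)\,\ell(b,z).\tag{7}$$
Put $M_\gamma(a,b)=0$ if $P(a)=0$ or $P(b)=0$, and put $M_\gamma=0$ if $\gamma$ has probability zero under $\mu$. Since $P(y)k(a,y)\le P(y\mid a)$, and likewise for $\ell$, we have $0\le M_\gamma\le1$.

**Lemma 3.3.** *There are vectors with $M_\gamma(a,b)=\langle u_\gamma(a),v_\gamma(b)\rangle$ for all $a,b$, such that $\mathbb E_P\|u_\gamma(A)\|^2$ and $\mathbb E_P\|v_\gamma(B)\|^2$ are at most $2^{\lambda L}$.*

*Proof.* Let $\mathsf K\colon L_2(P_Y)\to L_2(P_A)$ be the operator with kernel $k$, and let $p=1/(1-\lambda)$. For $G\ge0$ we have $0\le\mathsf KG\le\mathbb E_P[G(Y)\mid A]$. So Lemma 3.2(iii) gives $\|\mathsf KG\|_2\le\|G\|_p$.

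Each function $k(a,\cdot)$ has mean at most 1 under $P_Y$ and is bounded by $2^L$. Therefore
$$\|k(a,\cdot)\|_p\le2^{L(p-1)/p}=2^{\lambda L}.$$
It follows that
$$\|\mathsf K\|_{S_4}^4=\|\mathsf K\mathsf K^*\|_{S_2}^2=\mathbb E_{a\sim P_A}\big\|\mathsf K\,k(a,\cdot)\big\|_2^2\le2^{2\lambda L}.$$
The operator $\mathsf L$ with kernel $\ell$ satisfies the same bound. The operator $\mathsf F\colon L_2(P_Z)\to L_2(P_Y)$ with kernel $\phi_\pi$ has $\|\mathsf F\|_{S_2}\le1$, because $0\le\phi_\pi\le1$.

By (7), $M_\gamma$ is the kernel of $\mathsf K\mathsf F\mathsf L^*$. Hölder's inequality bounds the trace norm of this operator by $2^{\lambda L}$. Write its singular value decomposition as $M_\gamma(a,b)=\sum_i\sigma_ie_i(a)e_i'(b)$. Take $u_\gamma(a)=(\sqrt{\sigma_i}\,e_i(a))_i$ and $v_\gamma(b)=(\sqrt{\sigma_i}\,e_i'(b))_i$, extended by zero off the supports. ∎

*Proof of Theorem 2.4.* Given $(s,t)$, generate $(X,Y,Z)$ as in Section 2.1, draw $\Gamma$, and use the label $\Lambda=(X,\Gamma)$. The probability of the label $(x,\gamma)$ is
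$$m^{-n}\Big(\sum_y\kappa(y\mid a)f_\gamma(x,y)\Big)\Big(\sum_z\kappa(z\mid b)g_\gamma(x,z)\Big),$$
which has the required product form. For this label use the vectors $u_\gamma(x,s)$ and $v_\gamma(x,t)$, taken to be zero if $\gamma$ has probability zero under $\mu$.

*Information and norm.* Since $X$ is independent of $(S,T)$,
$$I(\Lambda;ST)=I(\Gamma;ST\mid X)\le I(\Gamma;AB)\le10^{-4}n.$$
By Lemma 3.3, the norm is at most $2^{\lambda L}=2^{3000Kn/m}$.

*Intersecting inputs.* Take any $(s,t)$, and condition on a label $(x,\gamma)$ of positive probability. Then $Y$ and $Z$ are independent, with distributions proportional to $\kappa(y\mid a)f_\gamma(x,y)$ and $\kappa(z\mid b)g_\gamma(x,z)$. Whenever $P(a),P(b)>0$, these distributions are $P(y\mid a)$ and $P(z\mid b)$, whether or not $s$ and $t$ intersect.

So $M_\gamma(a,b)$ is always at most the conditional probability that Charlie accepts. In particular, the scheme accepts a pair with $|s\cap t|=1$ with probability at most $10^{-3}$.

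*Disjoint inputs.* Under $\mu$, the scheme's acceptance probability is the probability that Charlie accepts and neither $k_\Gamma(A,Y)$ nor $\ell_\Gamma(B,Z)$ exceeds $2^L$.

The mean of $\log k_\Gamma(A,Y)$ is $I(A;Y\mid\Gamma)\le2n$. Its negative part has mean at most $\max_{0<u<1}u\log(1/u)<1$. By Markov's inequality,
$$\Pr[k_\Gamma(A,Y)>2^L]\le\frac{2n+1}{L}\le10^{-3}.$$
The same holds for $\ell_\Gamma$. Hence the scheme accepts with probability at least $0.997$. ∎

## 4 The analysis of hybrid schemes

We now prove Theorem 2.5. Fix a scheme as in that theorem, let $(S,T)\sim\nu^n$, and let $\Lambda$ be its label. For disjoint $s,t$,
$$\Pr[\Lambda=r,\ S=s,\ T=t]=3^{-n}p_r(s)q_r(t).\tag{8}$$

### 4.1 Resampling

For $\alpha\subseteq[n]$, define $S^\alpha$ as follows. Given $(\Lambda,S,T)$, choose among the sets $s$ that agree with $S$ outside $\alpha$ and are disjoint from $T$, with probability proportional to $p_\Lambda(s)$. By (8), this is a fresh sample from the distribution of $S$ given $(\Lambda,S_{\bar\alpha},T)$.

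Define $T^\beta$ symmetrically, and sample it independently of $S^\alpha$ given $(\Lambda,S,T)$. Put
$$\mathcal M(\alpha,\beta)=\mathbb E\,M_\Lambda(S^\alpha,T^\beta)\in[0,1],\qquad\mathcal M_0=\mathbb E\,M_\Lambda(S,T)\ge0.995.$$
We regard $(\alpha,\beta)$ as a new instance of disjointness.

For fixed $\alpha,\beta$, let $W=(S_{\bar\alpha},T_{\bar\beta})$. For a possible value $w$ of $W$, let $\mathcal S(w)$ consist of the sets $s$ that agree with $w$ outside $\alpha$ and contain no $j\in\alpha\setminus\beta$ for which $w$ specifies $T_j=1$. Define $\mathcal T(w)$ symmetrically. Two facts follow from the definitions.

- $\mathcal S(w)\times\mathcal T(w)$ is exactly the set of pairs that agree with $w$ and have no common element outside $\alpha\cap\beta$.
- If $T$ misses $\alpha\cap\beta$, then $S^\alpha$ is drawn from $\mathcal S(W)$ with probability proportional to $p_\Lambda$. The symmetric statement holds for $T^\beta$.

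**Lemma 4.1.** *There are vectors of squared length at most $2^d$ such that $\mathcal M(\alpha,\beta)=\langle\mathbf u(\alpha),\mathbf v(\beta)\rangle$ for all $\alpha,\beta$. Moreover, $\mathcal M(\alpha,\beta)=\mathcal M_0$ whenever $\alpha\cap\beta=\emptyset$.*

*Proof.* Let $\mathbf u(\alpha)=\mathbb E[u_\Lambda(S^\alpha)\mid\Lambda,S,T]$, viewed as an element of the $L_2$ space of vector-valued functions of $(\Lambda,S,T)$. Define $\mathbf v(\beta)$ similarly. Conditional independence gives the inner product formula. The pair $(\Lambda,S^\alpha)$ is distributed as $(\Lambda,S)$, so Jensen's inequality gives $\|\mathbf u(\alpha)\|^2\le2^d$. The same holds for $\mathbf v(\beta)$.

Suppose that $\alpha\cap\beta=\emptyset$, and condition on $(\Lambda,W)$. By (8) and the two facts above, both $(S,T)$ and $(S^\alpha,T^\beta)$ are distributed on $\mathcal S(W)\times\mathcal T(W)$ proportionally to $p_\Lambda(s)q_\Lambda(t)$. Hence $\mathcal M(\alpha,\beta)=\mathcal M_0$. ∎

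### 4.2 Instances with a unique intersection

Let $\mathcal M_1$ be the average of $\mathcal M(\alpha,\beta)$ over all pairs with $|\alpha\cap\beta|=1$. Equivalently, the common element $i$ is uniform, and the other coordinates of $(\alpha,\beta)$ have distribution $\nu^{n-1}$.

**Lemma 4.2.** $\mathcal M_1\le\mathcal M_0-0.01$.

*Proof.* Fix $\alpha,\beta$ with $\alpha\cap\beta=\{i\}$. For a label $r$, a possible value $w$, and $j\in\{0,1\}$, let
$$p^j=\sum_{s\in\mathcal S(w):\,s_i=j}p_r(s),\qquad q^j=\sum_{t\in\mathcal T(w):\,t_i=j}q_r(t).$$
By (8), for $(j,j')\ne(1,1)$,
$$\Pr[\Lambda=r,\ W=w,\ S_i=j,\ T_i=j']=3^{-n}p^jq^{j'}.$$
Let $\mathcal E$ be the event that $S_i=T_i=0$ and $S^\alpha_i=T^\beta_i=1$. We show that the scheme rarely accepts on $\mathcal E$, and that $\mathcal E$ has constant probability on average.

**Acceptance on $\mathcal E$.** Take $s\in\mathcal S(w)$ and $t\in\mathcal T(w)$ with $s_i=t_i=1$. Then $s\cap t=\{i\}$, and the pair $(s,t)$ determines $w$. If $p^0q^0>0$, then
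$$\Pr[\mathcal E,\ \Lambda=r,\ S^\alpha=s,\ T^\beta=t]=3^{-n}p^0q^0\,\frac{p_r(s)}{p^0+p^1}\,\frac{q_r(t)}{q^0+q^1}\le3^{-n}p_r(s)q_r(t).$$
If $p^0q^0=0$, this probability is zero. There are $3^{n-1}$ pairs with $s\cap t=\{i\}$, and the scheme accepts each with probability at most $0.005$. Therefore
$$\mathbb E\big[1_{\mathcal E}\,M_\Lambda(S^\alpha,T^\beta)\big]\le0.005/3,$$
and so
$$\mathcal M(\alpha,\beta)\le1-\Pr[\mathcal E]+0.002.\tag{9}$$

**The probability of $\mathcal E$.** Consider the following functions of $(\Lambda,W)$:
$$\xi=\frac{p^1}{p^0+p^1}=\Pr[S_i=1\mid\Lambda,W,T_i=0],\qquad\xi'=\frac{q^1}{q^0+q^1}=\Pr[T_i=1\mid\Lambda,W,S_i=0].$$
Then $\Pr[\mathcal E]=\mathbb E[1_{S_i=T_i=0}\,\xi\xi']$. Define
$$J=I(S_i;\Lambda\mid W,T_i)+I(T_i;\Lambda\mid W,S_i).$$
Given $W$ and $T_i=0$, the bit $S_i$ is uniform. Given $T_i=1$, it is constant. The same holds with the roles exchanged, so
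$$J=\mathbb E\big[1_{T_i=0}(1-h(\xi))\big]+\mathbb E\big[1_{S_i=0}(1-h(\xi'))\big].$$
Since $1-h(1/4)>1/6$, the event that $S_i=T_i=0$ and $\min(\xi,\xi')<1/4$ has probability at most $6J$. Hence
$$\Pr[\mathcal E]\ge\tfrac1{16}\big(\tfrac13-6J\big).\tag{10}$$

We bound the average of $J$ by the direct-sum argument of [BJKS04]. Draw $(\alpha^*,\beta^*)\sim\nu^n$ independently of $(\Lambda,S,T)$, and let
$$O=(\alpha^*,\beta^*,S_{\overline{\alpha^*}},T_{\overline{\beta^*}}).$$
The pairs $(S_i,T_i)$ are independent given $O$, and $O$ is independent of $\Lambda$ given $(S,T)$. Therefore
$$\sum_iI(S_iT_i;\Lambda\mid O)\le I(ST;\Lambda\mid O)\le I(ST;\Lambda)\le10^{-4}n.$$
Fix $i$, and let $W$ correspond to the pair $(\alpha^*\cup\{i\},\beta^*\cup\{i\})$. With probability $1/3$ we have $(\alpha_i^*,\beta_i^*)=(1,0)$, and then $O$ reveals exactly $(W,T_i)$ about the input. With probability $1/3$ it reveals exactly $(W,S_i)$. Otherwise it reveals both $S_i$ and $T_i$.

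Thus the $i$-th term of the sum is one third of the average of $J$ over pairs with intersection $\{i\}$. The overall average of $J$ is at most $3\cdot10^{-4}$.

By (10), the average of $\Pr[\mathcal E]$ exceeds $0.02$. By (9), $\mathcal M_1\le0.982\le\mathcal M_0-0.01$. ∎

### 4.3 Proof of Theorem 2.5

The classical stage has now disappeared, and we finish with a version of Razborov's polynomial argument [Raz03]. For $\rho\in[-\frac12,\frac12]$, define a distribution on $\{0,1\}^2$ by
$$\nu_\rho(11)=\frac{1+2\rho}9,\qquad\nu_\rho(10)=\nu_\rho(01)=\frac{2-2\rho}9,\qquad\nu_\rho(00)=\frac{4+2\rho}9.$$
Its marginals are $\mathrm{Ber}(1/3)$, its correlation coefficient is $\rho$, and $\nu_{-1/2}=\nu$. Let
$$\Phi(\rho)=\mathbb E_{(\alpha,\beta)\sim\nu_\rho^n}\,\mathcal M(\alpha,\beta)\in[0,1].$$

Differentiate one coordinate at a time at $\rho=-1/2$. The values $00$, $01$ and $10$ of that coordinate give disjoint pairs, on which $\mathcal M=\mathcal M_0$. So Lemmas 4.1 and 4.2 give
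$$\big|\Phi'(-\tfrac12)\big|=\tfrac29\,n\,(\mathcal M_0-\mathcal M_1)\ge\frac n{450}.\tag{11}$$

Next expand $\mathbf u$ and $\mathbf v$ in the orthonormal Fourier basis of $\mathrm{Ber}(1/3)^n$. This gives
$$\Phi(\rho)=\sum_{\omega\subseteq[n]}\rho^{|\omega|}\langle\hat{\mathbf u}(\omega),\hat{\mathbf v}(\omega)\rangle=\sum_jc_j\rho^j.$$
By Cauchy–Schwarz, Parseval and Lemma 4.1, we have $\sum_j|c_j|\le2^d$.

Let $k=\lceil d\rceil+1$ and $\Phi_k(\rho)=\sum_{j\le k}c_j\rho^j$. On $[-\frac12,\frac12]$,
$$|\Phi-\Phi_k|\le2^{d-k-1}\le\tfrac14,\qquad|\Phi'-\Phi_k'|\le2^{d-k}(k+1)\le k.$$
The Markov brothers' inequality bounds $|\Phi_k'|$ by $\frac52k^2$ on this interval. Hence $|\Phi'(-\frac12)|\le4k^2\le4(d+2)^2$. Together with (11), this gives $(d+2)^2\ge n/1800$, and so $d\ge\sqrt n/43-2$. ∎

## 5 Open problems and concluding remarks

- Our bound does not cover protocols in which all three players interact, where $\Omega(\sqrt N)$ remains the best bound we know. A message from Charlie multiplies the distribution by a function of $(y,z)$, and this destroys the Markov chain (4).

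- Do listener protocols, or even simultaneous protocols, need $\Omega(N)$ bits? The exponent $2/3$ comes from comparing $n/m$ in Theorem 2.4 with $\sqrt n$ in Theorem 2.5, and neither quantity can be improved within this argument. Even without communication, the operator $\mathbb E[\,\cdot\mid A]$ on functions of $Y$ has $\|\cdot\|_{S_4}^4=(1+1/m)^n$. Theorem 2.5 is matched by the quantum protocol of [AA05]. A better bound would have to use more about Charlie's test than its norm.

- Can the square-root barrier be passed for one-way protocols with four or more players?

- For $m\ge C\sqrt n$, the pointer instances of Section 2.1 have listener complexity $\Theta(n)$. It would be interesting to find the leading constant and its dependence on the error, in the spirit of [BGPW13, DFHL18].
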